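\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{problem}{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\mathrm{ad}}

\title{Equations, weak second order logic, and automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Diophantine problem in $\Aut(F_n)$ and in $\Out(F_n)$ is undecidable for $n\geq 4$, and that their elementary theories are undecidable for $n\geq 3$. The main result is an analogue of the Davis--Putnam--Robinson--Matiyasevich theorem: for $n\geq 4$, a relation on the subgroup $\Aut(F_{n-2})$ is definable by equations in either group if and only if it is computably enumerable. In particular, the weak second order logic of this subgroup is first-order expressible in the ambient group, and its finitely generated subgroups are uniformly definable by equations.
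\end{abstract}

\tableofcontents

\section{Introduction}

Three questions have guided the logical study of individual groups. The first, modelled on Hilbert's tenth problem, asks for an algorithm that recognizes the solvable finite systems of equations. The second, due to Tarski, asks whether the elementary theory is decidable. The third, due to Malcev, asks which subgroups are definable. For a free group $F_n$ all three have tame answers. Equations are decidable \cite{Makanin}, the theory is decidable \cite{KM06} and stable \cite{Sela}, and every proper definable subgroup is cyclic \cite{KM13,PPST}. Equations are also decidable in all hyperbolic groups \cite{DG}.

At the other extreme lie the \emph{rich} groups of Kharlampovich, Myasnikov and Sohrabi \cite{KMS}, in which first-order formulas express everything that weak second order formulas do. Among them are $\GL_n(\Z)$ for $n\geq3$, many higher rank lattices, and many metabelian groups \cite{KMS,AM,KMO}. Equations in $\GL_n(\Z)$, $n\geq 3$, are undecidable as well \cite{MS}. In matrix groups the arithmetic is usually extracted from a Heisenberg subgroup.

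The groups $\Aut(F_n)$ and $\Out(F_n)$ are often compared with both of these classes. They map onto $\GL_n(\Z)$, but their solvable subgroups are virtually abelian, so the usual source of arithmetic is missing. They are acylindrically hyperbolic \cite{BF,GH}, so by a theorem of Andr\'e and Fruchter \cite{AF} they have the same positive theory as a free group. Moreover, $\Out(F_2)$ is virtually free, and its Diophantine problem is decidable. To our knowledge, the questions of Hilbert and Tarski had not been answered for these groups in any rank $n\geq3$.

We show that, for $n\geq4$, equations in these groups are as expressive on the subgroup $\Aut(F_{n-2})$ as they could possibly be: \emph{every computably enumerable relation on $\Aut(F_{n-2})$ is Diophantine in $\Aut(F_n)$ and in $\Out(F_n)$} (Theorem~\ref{th:main}). The Diophantine problem is undecidable in these groups, in all their subgroups of finite index, and in the kernels of their actions on $\Z^n$ (Theorem~\ref{th:H10}). The ring $\Z$ is interpretable already for $n=3$, so Tarski's question has a negative answer for all $n\geq3$ (Theorem~\ref{th:Tarski}). It follows from the main theorem that $\Aut(F_{n-2})$ is rich relative to the ambient group, and we obtain a complete answer to Malcev's question for its subgroups (Corollary~\ref{co:rich}). A simpler argument shows that equations are undecidable in the Torelli groups of closed surfaces of genus at least three (Theorem~\ref{th:Torelli}).

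The method is as follows. Using centralizers, we define a subgroup $F_{n-1}\rtimes(F_{n-2}\times F_{n-2})$ together with its projection onto $F_{n-2}\times F_{n-2}$. This subgroup acts on a tree. Given a finitely generated subgroup $H$ of the quotient, we lift its generators to elements with long non-repeating paths in the tree, and write one quadratic equation with these lifts as coefficients. The geometry of the tree confines all solutions to the subgroup generated by the lifts. The symmetries of the equation produce enough solutions to cover $H$. Thus $H$ is Diophantine, and the theorems of Higman and Mihailova give the rest.

Several ingredients have antecedents. B\"uchi and Senger \cite{BS} and Ciobanu and Garreta \cite{CG} showed that equations in free monoids and free groups become undecidable once the abelianization map is added to the language. Our quotient map is non-abelian and is defined inside the group itself. Long non-repeating coefficients go back to Merzlyakov \cite{Merz}, and our treatment of the quadratic equation uses surfaces as in Culler \cite{Culler} and tracks as in Dunwoody \cite{Dunwoody}. Direct products of transvection groups and their centralizers were studied by Bridson and Wade \cite{BW}; we prove the little that we need about them.

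\section{Diophantine sets and relative richness}

\subsection{Definitions}

We write $[x,y]=xyx^{-1}y^{-1}$ and $x^y=y^{-1}xy$, and abbreviate ``computably enumerable'' to c.e. Formulas may contain parameters unless we say otherwise.

Let $\Gamma$ be a group. A set $S\subseteq\Gamma^m$ is \emph{Diophantine} in $\Gamma$ if there is a finite system of equations $\Sigma(\bar y,\bar x)$, with coefficients in $\Gamma$, such that $\bar g\in S$ exactly when $\Sigma(\bar g,\bar x)$ has a solution in $\Gamma$. No inequations or disjunctions are allowed. Diophantine sets are closed under finite intersections, Cartesian products, projections, and preimages under word maps with coefficients. The centralizer of a finite set is Diophantine, and so is the product $AB$ of two Diophantine subsets of $\Gamma$. The \emph{Diophantine problem} in $\Gamma$ is to decide whether a given finite system with coefficients has a solution.

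If $\Gamma$ is finitely generated and has decidable word problem, then its Diophantine sets are c.e.\ and its definable sets are arithmetic. This applies to $\Aut(F_n)$ and $\Out(F_n)$.

The weak second order logic of a group $H$ is the first-order logic of the structure $HF(H)$ of hereditarily finite sets over $H$. The following is a relative version of the central notion of \cite{KMS}.

\begin{definition}
A subgroup $H\leq\Gamma$ is \emph{rich in $\Gamma$} if every subset of $H^m$, $m\geq1$, that is definable in the weak second order logic of $H$ is first-order definable in $\Gamma$.
\end{definition}

\subsection{A criterion}

We use two classical results. By Higman's theorem \cite{Higman}, a finitely generated group with a c.e.\ set of defining relations embeds in a finitely presented group. Mihailova \cite{Mih} observed that if $F/N$ is finitely presented, with $F$ free of finite rank, then
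$$M(F,N)=\{(f,f')\in F\times F\mid fN=f'N\}$$
is finitely generated. Consequently $F_2\times F_2$ has a finitely generated subgroup with undecidable membership problem.

\begin{prop}\label{pr:criterion}
Let $K\leq\Gamma$ be a non-abelian free group of finite rank. Suppose that every finitely generated subgroup of $K\times K$ is a Diophantine subset of $\Gamma^2$. Then every c.e.\ set $S\subseteq K^m$ is Diophantine in $\Gamma$.
\end{prop}

\begin{proof}
Let $B=K_1*\cdots*K_m$ be the free product of $m$ copies of $K$. For $\bar w\in K^m$ let $b(\bar w)=w_1\cdots w_m\in B$, where $w_i$ is taken in $K_i$. The map $b$ is injective. Consider the HNN extension
$$\Lambda=\langle B*\langle s\rangle,\ t\mid [s^{b(\bar w)},t]=1,\ \bar w\in S\rangle.$$
The conjugates of $s$ by elements of $B$ freely generate a free group. Hence, by Britton's lemma, $[s^{b(\bar w)},t]=1$ in $\Lambda$ if and only if $\bar w\in S$.

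Embed $\Lambda$ in a finitely presented group $F/N$. We may take $F$ to be a finitely generated subgroup of $K$. Lift the resulting map $B*\langle s\rangle*\langle t\rangle\to F/N$ to a homomorphism $\sigma$ into $F$, and let $\sigma_i\colon K\to K$ be its restriction to $K_i$. Then $\bar w\in S$ if and only if
$$\exists y_1\ldots\exists y_m\ \Big(\bigwedge_{i=1}^m y_i=\sigma_i(w_i)\ \wedge\ \big([\sigma(s)^{y_1\cdots y_m},\sigma(t)],\,1\big)\in M(F,N)\Big).$$
The graphs of the $\sigma_i$ and the group $M(F,N)$ are finitely generated subgroups of $K\times K$. So this condition is Diophantine.
\end{proof}

\section{Quadratic equations in groups acting on trees}\label{se:quadratic}

Throughout this section $x_1,\ldots,x_{2r}$ are elements of a group $G$, and
$$W(\bar X)=[X_1,X_2]\cdots[X_{2r-1},X_{2r}].$$
We study the solutions in $G$ of the equation
\begin{equation}\label{eq:W}
W(\bar X)=W(\bar x).
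\end{equation}

\subsection{Confining the solutions}

Let $G$ act without inversions on a simplicial tree $T$ with base vertex $o$. Paths are sequences of consecutive oriented edges and may backtrack. The reverse of a path $P$ is denoted by $\overline P$.

Fix a path $P_i$ from $o$ to $x_io$ for each $i$. A word in the $x_i$ spells a path from $o$: after a prefix with value $h$, the letter $x_i$ contributes $hP_i$, and the letter $x_i^{-1}$ contributes $hx_i^{-1}\overline{P_i}$. Let $\Pi$ be the bi-infinite path spelled by the powers of $W(\bar x)$. The element $W(\bar x)$ shifts it by one period. Let $\beta$ be the number of places per period at which $\Pi$ backtracks.

A \emph{window} of a path is a block of four consecutive edges, together with its position in the path. A window $\omega$ of $P_i$ is \emph{good} if
\begin{itemize}
\item[1)] $\omega$ does not backtrack, and only the identity of $G$ fixes it;
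\item[2)] exactly one window in each period of $\Pi$ is a $G$-translate of $\overline\omega$.
\end{itemize}
The window in 2) is necessarily the copy of $\overline\omega$ in the letter $x_i^{-1}$.

\begin{prop}\label{pr:rigid}
Suppose that each $P_i$ has more than $12\beta+36r$ good windows. Then all entries of every solution of \eqref{eq:W} in $G$ belong to $\langle x_1,\ldots,x_{2r}\rangle$.
\end{prop}

\begin{proof}
Put $J=\langle x_1,\ldots,x_{2r}\rangle$. Let $S$ be the compact oriented surface of genus $r$ with one boundary component. Its fundamental group is free on the $X_i$, and the boundary represents $W$. A solution is a homomorphism $f\colon\pi_1S\to G$ with $f(W)=W(\bar x)$. We have to show that $f^{-1}(J)=\pi_1S$.

\medskip\noindent\emph{Step 1: a system of arcs.}
Subdivide $\partial S$ according to the edges in one period of $\Pi$, and extend the subdivision to a triangulation of $S$. Let $\ell$ be the boundary line of the universal cover $\widetilde S$ whose stabilizer is $\langle W\rangle$. Map $\ell$ to $\Pi$ edge by edge, and extend this $f$-equivariantly to $\partial\widetilde S$. Send the interior vertices equivariantly to vertices of $T$, and send each interior edge linearly to a geodesic.

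The boundary of each triangle maps onto a possibly degenerate tripod. So the midpoint of an edge of $T$ has either no preimage or two preimages on this boundary, and these pairs are unlinked. Join the pairs by disjoint arcs inside the triangles, equivariantly. The result projects to a compact $1$-manifold in $S$. Discard its closed components.

We obtain disjoint arcs in $S$ that pair off the midpoints of the edges of $\partial S$. The two ends of any lifted arc have the same image in $T$.

\medskip\noindent\emph{Step 2: almost all neighbouring arcs are parallel.}
The ends of the arcs cut $\partial S$ into intervals, which we call \emph{gaps}. Cut $S$ along the arcs, and let $v(Y)$ be the number of gaps in a piece $Y$. There are twice as many gaps as arcs, so
$$1-2r=\sum_Y\Big(\chi(Y)-\frac{v(Y)}2\Big).$$
A disc with one gap contributes $1/2$. Its gap joins two consecutive boundary edges whose lifts map to the same edge of $T$, so there are at most $\beta$ such discs. A disc with two gaps, which we call a \emph{rectangle}, contributes $0$. Every other piece contributes at most $-v(Y)/6$. Hence the number of gaps outside rectangles is at most
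$$\beta+6\Big(\frac\beta2+2r-1\Big)<4\beta+12r.$$

A window spans three gaps, and each gap is spanned by three windows. Therefore, for every $i$, the letter $x_i$ on $\partial S$ contains a good window $\omega_i$ whose three gaps all lie in rectangles. Let $\alpha_i$ be the arc starting at its first edge.

\medskip\noindent\emph{Step 3: the other end of $\alpha_i$.}
Lift this window to $\ell$. Its image in $T$ is $h\omega_i$ for some $h\in J$. The three lifted rectangles form a strip joining it to a window on a boundary line $\gamma\ell$, where $\gamma\in\pi_1S$. Since $S$ is oriented, the second window meets the four arcs of the strip in the opposite order. Since $\omega_i$ does not backtrack, the image of the second window is $h\overline{\omega_i}$.

Translating by $\gamma^{-1}$, we get a window of $\Pi$ equal to $f(\gamma)^{-1}h\overline{\omega_i}$. By 2), it is the copy of $\overline{\omega_i}$ in a letter $x_i^{-1}$. Thus it equals $h'\overline{\omega_i}$ for some $h'\in J$. By 1), $f(\gamma)=hh'^{-1}\in J$.

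So $\alpha_i$ joins the letter $x_i$ to the letter $x_i^{-1}$ on $\partial S$. Moreover, since $f(W)\in J$, whenever a lift of $\alpha_i$ joins $\gamma_1\ell$ to $\gamma_2\ell$ we have
\begin{equation}\label{eq:cosets}
f(\gamma_1)J=f(\gamma_2)J.
\end{equation}

\medskip\noindent\emph{Step 4: the arcs $\alpha_i$ fill the surface.}
Cut $S$ along $\alpha_1,\ldots,\alpha_{2r}$ only. The ends of these arcs occur on $\partial S$ in the order of the letters of $W$. Hence the boundary circles of the cut surface correspond to the vertex classes of the standard $4r$-gon with boundary word $W$, and there is just one such class. So the cut surface is connected. Its Euler characteristic is $(1-2r)+2r=1$, so it is a disc.

It follows that the graph $\partial S\cup\alpha_1\cup\dots\cup\alpha_{2r}$ carries $\pi_1S$, and its preimage in $\widetilde S$ is connected. Every boundary line $\gamma\ell$ can therefore be reached from $\ell$ by a chain of boundary lines joined by lifts of the $\alpha_i$. By \eqref{eq:cosets}, $f(\gamma)\in J$ for all $\gamma$.
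\end{proof}

\subsection{Producing solutions}

The moves in the next proof are the classical interchange and slide of handles.

\begin{lemma}\label{le:moves}
Let $\pi\colon G\to Q$ be a homomorphism. Suppose that $\pi(x_1)=1$, that $\pi(x_{2j})=1$ for all $j$, and that $\pi(x_3),\pi(x_5),\ldots,\pi(x_{2r-1})$ generate a subgroup $H\leq Q$ as a monoid. Then for every $h\in H$ there is a solution of \eqref{eq:W} in $G$ with $\pi(X_1)=h$.
\end{lemma}

\begin{proof}
Consider only solutions with $\pi(X_{2j})=1$ for all $j$, and call $(\pi(X_1),\pi(X_3),\ldots)$ the \emph{trace} of such a solution. Let $(A,B)$ and $(C,D)$ be two adjacent pairs of its entries. Each of the substitutions
\begin{align*}
(A,B,C,D)&\mapsto(C,\ D,\ A^z,\ B^z), && z=[C,D],\\
(A,B,C,D)&\mapsto(Az,\ B^z,\ C^z,\ DC^{-1}z), && z=B^{-1}C,
\end{align*}
preserves $[A,B][C,D]$. This is immediate for the first. For the second, the new product is
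$$(ABA^{-1}z^{-1}B^{-1}z)(z^{-1}Cz\,DC^{-1}D^{-1})=ABA^{-1}\,z\,DC^{-1}D^{-1}=[A,B][C,D].$$
Both substitutions keep the even entries in $\ker\pi$. On adjacent entries of the trace they act by $(s,t)\mapsto(t,s)$ and $(s,t)\mapsto(st,t)$. Starting from the solution $\bar x$, we can therefore multiply the first entry of the trace by the generators of $H$ in any order, any number of times.
\end{proof}

\section{Automorphism groups of free groups}

In this section $\A$ is either $\Aut(F_n)$ or $\Out(F_n)$, and $\IA$ is the kernel of $\A\to\GL_n(\Z)$. An automorphism and its image in $\A$ are denoted by the same symbol, and $\ad_u$ is the automorphism $x\mapsto uxu^{-1}$. The pointwise stabilizer in $\Aut(F_n)$ of a non-abelian subgroup of $F_n$ embeds in $\Out(F_n)$. In particular, $\Aut(F_{n-2})$, acting trivially on the last two basis elements, is a subgroup of $\A$.

\begin{theorem}\label{th:main}
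Let $n\geq4$ and $m\geq1$. A subset of $\Aut(F_{n-2})^m$ is Diophantine in $\A$ if and only if it is computably enumerable.
\end{theorem}

\begin{theorem}\label{th:H10}
Let $n\geq4$, and let $\Gamma\leq\A$ contain a subgroup of finite index in $\IA$. Then the Diophantine problem in $\Gamma$ is undecidable. More precisely, there are a subgroup $L\cong F_2\times F_2$ of $\Gamma$ and a fixed finite system $\Sigma(y,\bar x)$ over $\Gamma$ such that no algorithm decides, given $g\in L$, whether $\Sigma(g,\bar x)$ has a solution in $\Gamma$.
\end{theorem}

Until the proof of Theorem~\ref{th:main}, $\Gamma$ denotes a subgroup of $\A$ containing a subgroup of finite index in $\IA$.

\subsection{Definability of groups of transvections}

Let $n\geq3$ and write $F_n=E*\langle d\rangle$. For $w\in E$ define automorphisms that fix $E$ pointwise by
$$\rho_w(d)=dw,\qquad\lambda_w(d)=w^{-1}d.$$
Then $\rho$ and $\lambda$ are embeddings of $E$ in $\A$ with commuting images. They send $[E,E]$ into $\IA$.

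\begin{lemma}\label{le:fixed}
Let $V\leq E$ be non-abelian. The elements of $F_n$ fixed by $\lambda(V)$ are those of $E$. The conjugacy classes fixed by $\lambda(V)$ are those that meet $E$.
\end{lemma}

\begin{proof}
Write an element in normal form, with possibly trivial syllables from $E$ separated by letters $d^{\pm1}$. The automorphism $\lambda_u$ changes only the syllables that precede a letter $d$ or follow a letter $d^{-1}$. It sends such a syllable $y$ to $yu^{-1}$, $uy$ or $uyu^{-1}$. The last case is that of a subword $d^{-1}yd$, and then $y\neq1$. So the result is again in normal form.

If $d^{\pm1}$ occurs, there is at least one such syllable. It takes infinitely many values as $u$ runs over $V$, because centralizers of non-trivial elements are cyclic. This proves the first statement. The same argument applies to cyclic normal forms, whose finite set of syllables is an invariant of the conjugacy class.
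\end{proof}

\begin{lemma}\label{le:centralizer}
There is a finite set $U\subset E$ such that the elements $\lambda_u,\ad_u$, $u\in U$, belong to $\Gamma$ and their common centralizer in $\A$ is $\rho(E)$. In particular, $\Gamma\cap\rho(E)$ is Diophantine in $\Gamma$.
\end{lemma}

\begin{proof}
Take non-commuting $u_1,u_2\in[E,E]$. Let $U$ consist of $u_1,u_2$ and their conjugates by the elements of a basis of $E$. After replacing $u_1,u_2$ by powers, we have $\lambda_u,\ad_u\in\Gamma$ for all $u\in U$. The common centralizer of $u_1$ and $u_2$ is trivial, so an automorphism of $F_n$ that fixes $U$ pointwise fixes $E$ pointwise.

Clearly $\rho(E)$ commutes with all $\lambda_u$ and $\ad_u$. Conversely, suppose that $\varphi$ commutes with them in $\A$. We use the standard fact that an automorphism which maps $E$ onto $E$ sends $d$ to $yd^{\varepsilon}z$, with $y,z\in E$ and $\varepsilon=\pm1$. For such an automorphism, $\varphi\lambda_u(d)=\lambda_u\varphi(d)$ reads
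\begin{equation}\label{eq:commute}
\varphi(u)^{-1}\,y\,d^{\varepsilon}z=y\,(u^{-1}d)^{\varepsilon}z.
\end{equation}
For $u\neq1$ this forces $\varepsilon=1$ and $\varphi(u)=yuy^{-1}$.

\medskip\noindent Case 1. Let $\A=\Aut(F_n)$. Commuting with $\ad_u$ means fixing $u$. So $\varphi$ fixes $E$ pointwise. By \eqref{eq:commute}, $\varepsilon=1$ and $y$ commutes with $U$. Hence $y=1$ and $\varphi=\rho_z$.

\medskip\noindent Case 2. Let $\A=\Out(F_n)$. Then $\varphi$ permutes the conjugacy classes fixed by $\lambda(\langle U\rangle)$. By Lemma~\ref{le:fixed}, every element of $\varphi(E)$ is conjugate into $E$. A finitely generated group acting on a tree by elliptic elements fixes a vertex \cite[I.6.5]{Serre}. Applied to the HNN splitting of $F_n$ with vertex group $E$, this shows that $\varphi(E)$ is conjugate into $E$. Both are free factors of rank $n-1$, so we may choose the representative $\varphi$ with $\varphi(E)=E$.

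Composing with $\ad_{y^{-1}}$, we may also assume that $y=1$. The automorphisms $\varphi\lambda_u\varphi^{-1}$ and $\lambda_u$ fix $E$ pointwise and agree in $\Out(F_n)$, so they are equal. Now \eqref{eq:commute} gives $\varepsilon=1$ and $\varphi(u)=u$ for $u\in U$. Hence $\varphi\in\rho(E)$.
\end{proof}

From now on in this section $n\geq4$, and
$$F_n=K*\langle c\rangle*\langle d\rangle,\qquad K=F_{n-2},\qquad E=K*\langle c\rangle,\qquad E'=K*\langle d\rangle.$$
Let $\rho',\lambda'\colon E'\to\A$ be the analogous embeddings for the letter $c$. Put
$$Q=\lambda'(K)\times\rho'(K)\cong K\times K.$$
The element $(u,v)=\lambda'_u\rho'_v$ fixes $K$ and $d$, and sends $c$ to $u^{-1}cv$. For $q\in Q$ and $w\in E$ we have $q\rho_wq^{-1}=\rho_{q(w)}$. Thus $\rho(E)Q\cong E\rtimes Q$. This holds in $\Out(F_n)$ too, since all these automorphisms fix $K$. Set
$$N=\Gamma\cap\rho(E),\qquad Q_\Gamma=(\Gamma\cap\lambda'(K))\times(\Gamma\cap\rho'(K)),\qquad G=N\rtimes Q_\Gamma,$$
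and let $\pi\colon G\to Q_\Gamma$ be the projection.

\begin{lemma}\label{le:projection}
The subgroups $N$, $Q_\Gamma$, $G$ and the graph of $\pi$ are Diophantine in $\Gamma$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:centralizer} to the letters $d$, $c$ and $c^{-1}$. It shows that $N$, $\Gamma\cap\rho'(E')$ and $\Gamma\cap\lambda'(E')$ are Diophantine. Choose non-commuting $v_1,v_2\in K$ with $\lambda_{v_1},\lambda_{v_2}\in\Gamma$. For $w\in E'$ we have
$$\lambda_{v_i}\rho'_w\lambda_{v_i}^{-1}=\rho'_{\lambda_{v_i}(w)}.$$
By Lemma~\ref{le:fixed}, $\rho'_w$ commutes with both $\lambda_{v_i}$ exactly when $w\in E\cap E'=K$. The same holds for $\lambda'_w$. So both factors of $Q_\Gamma$ are Diophantine, and hence so are $Q_\Gamma$ and $G$. Finally, $\pi(g)=q$ means that $q\in Q_\Gamma$ and $gq^{-1}\in N$.
\end{proof}

\subsection{An action on a tree}

Let $T$ be the Bass--Serre tree of $E$, viewed as the HNN extension of $K$ with stable letter $c$ and trivial edge group. Its vertices are the cosets $gK$, and $o=K$. Its positive edges are the elements $g\in E$, where $g$ goes from $gK$ to $gcK$. The action of $E$ extends to $E\rtimes Q$: the element $q=(u,v)$ sends the vertex $gK$ to $q(g)K$ and the edge $g$ to $q(g)u^{-1}$. This action preserves the set of positive edges.

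Two consecutive positive edges have the form $g$ and $gcw$ with $w\in K$. We call $w$ their \emph{label}. The group $E$ preserves labels, and $(u,v)\in Q$ changes the label $w$ to
\begin{equation}\label{eq:label}
c^{-1}\,u\,(u^{-1}cv\,w)\,u^{-1}=vwu^{-1}.
\end{equation}
Let $a,b$ be two elements of a basis of $K$, and put $w_j=a^{j^2}b^j$. A \emph{marker of type $j$}, for $j\geq1$, is a path of four positive edges with labels $w_j,w_{j+1},w_{j+2}$.

\begin{lemma}\label{le:markers}
A marker has trivial stabilizer in $E\rtimes Q$. Markers of different types lie in different orbits, and no marker lies in the orbit of a positive path with labels $1,1,1$.
\end{lemma}

\begin{proof}
By \eqref{eq:label}, for a positive path with labels $y_1,y_2,y_3$, the conjugacy class of $y_1^{-1}y_2$ in $K$ depends only on the orbit. The element $w_j^{-1}w_{j+1}$ has exponent sums $(2j+1,1)$ in $a,b$. This proves the second statement.

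Suppose that $z\cdot(u,v)$, with $z\in E$, fixes a marker of type $j$. Then $u$ commutes with $w_j^{-1}w_{j+1}$ and $w_{j+1}^{-1}w_{j+2}$. These two elements have linearly independent exponent sums, so they do not commute. Hence $u=1$, and then $v=1$ by \eqref{eq:label}. Finally $z=1$, since $E$ acts freely on edges.
\end{proof}

\subsection{Definability of finitely generated subgroups}

\begin{prop}\label{pr:subgroups}
Every finitely generated subgroup $H\leq Q_\Gamma$ is Diophantine in $\Gamma$.
\end{prop}

\begin{proof}
Identify $E$ with $\rho(E)$, so that $G\leq E\rtimes Q$ acts on $T$. Choose $r\geq2$ and $q_1,\ldots,q_{2r}\in H$ such that $q_1=1$, all $q_{2j}=1$, and $q_3,q_5,\ldots,q_{2r-1}$ generate $H$ as a monoid.

The group $N$ contains a subgroup of finite index in $[E,E]$. Fix a finite set $\mathcal T$ of words such that every $y\in[E,E]$ satisfies $yt\in N$ for some $t\in\mathcal T$. For a large integer $M$ and $1\leq i\leq2r$, put
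$$p_i=c\,w_{iM+1}\,c\,w_{iM+2}\cdots c\,w_{iM+M}\,c.$$
Choose $k_i\in K$ with $p_ic^{-M-1}k_i\in[E,E]$. Then choose $t_i\in\mathcal T$ such that
$$z_i=p_i\,c^{-M-1}\,k_i\,t_i\in N,$$
and set $x_i=z_iq_i\in G$. Thus $\pi(x_i)=q_i$. Read without cancellation, the word $z_i$ spells a path $P_i$ from $o$ to $z_io=x_io$, with one edge for each letter $c^{\pm1}$.

Form the path $\Pi$ as in Section~\ref{se:quadratic}. One period consists of $8r$ long stretches, which are translates of the paths of $p_i^{\pm1}$ and $c^{\pm(M+1)}$, and of the edges coming from the words $t_i$. The edges within a long stretch are either all positive or all negative, so it does not backtrack. Consequently there is a constant $C$, independent of $M$, such that $\beta\leq C$ and at most $C$ windows per period are not contained in a long stretch. Call these windows \emph{exceptional}.

The part $p_i$ of $P_i$ contains $M-2$ markers, and no type is repeated among all $i$. Let $\omega$ be one of them. By Lemma~\ref{le:markers} it has trivial stabilizer. By the same lemma, the only non-exceptional window in a period that is a translate of $\overline\omega$ is its copy in $x_i^{-1}$. Each exceptional window is a translate of the reverse of at most one of these markers. So each $P_i$ has at least $M-2-C$ good windows.

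Fix $M$ with $M-2-C>12C+36r$. We claim that
$$H=\{\pi(X_1)\mid \bar X\in G^{2r},\ W(\bar X)=W(\bar x)\}.$$
Indeed, Proposition~\ref{pr:rigid} shows that the right side is contained in $\pi(\langle x_1,\ldots,x_{2r}\rangle)=H$, and Lemma~\ref{le:moves} gives the reverse inclusion. The right side is Diophantine by Lemma~\ref{le:projection}.
\end{proof}

\subsection{Proofs of Theorems \ref{th:main} and \ref{th:H10}}

\begin{proof}[Proof of Theorem~\ref{th:H10}]
Each factor of $Q_\Gamma$ contains a copy of a subgroup of finite index in $[K,K]$. Hence $Q_\Gamma$ contains a subgroup $L\cong F_2\times F_2$. Let $H\leq L$ be finitely generated with undecidable membership problem, and let $\Sigma$ be a system defining $H$, as given by Proposition~\ref{pr:subgroups}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Diophantine sets are c.e., so only the converse needs proof. Take $\Gamma=\A$; then $Q_\Gamma=Q$. The embeddings $\rho,\lambda,\rho',\lambda'$ of $K$ are conjugate to one another by fixed automorphisms that permute $c^{\pm1},d^{\pm1}$. We may therefore pass between them in systems of equations. Identify $K$ with $\rho(K)$. By Proposition~\ref{pr:subgroups}, every finitely generated subgroup of $K\times K$ is a Diophantine subset of $\A^2$. By Proposition~\ref{pr:criterion}, every c.e.\ relation on $K$ is Diophantine.

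Let $a_1,\ldots,a_k$ be a basis of $K$, where $k=n-2$. Consider the following conditions on $g\in\A$ and $\bar y\in K^k$:
\begin{itemize}
\item[1)] $\bar y$ is a basis of $K$;
\item[2)] $g\rho_{a_i}g^{-1}=\rho_{y_i}$ and $g\lambda_{a_i}g^{-1}=\lambda_{y_i}$ for all $i$;
\item[3)] $g$ commutes with $\rho_c$, $\lambda_c$ and $\ad_d$.
\end{itemize}
They are Diophantine, because the set of bases is c.e. For a basis $\bar y$, they are satisfied by the element of $\Aut(K)$ that sends $\bar a$ to $\bar y$.

No other $g$ satisfies them with this $\bar y$. Indeed, two such elements differ by an element that centralizes $\lambda(E)$, $\rho(E)$ and $\ad_d$. By Lemma~\ref{le:centralizer}, its image in $\Out(F_n)$ lies in the centre of $\rho(E)$, which is trivial. If $\A=\Aut(F_n)$, it is therefore some $\ad_h$, where $h$ commutes with $d$ and is fixed by $\lambda(E)$. Thus $h\in\langle d\rangle\cap E=1$.

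We have shown that the injection $\Aut(K)\to K^k$, $\varphi\mapsto\varphi(\bar a)$, has a Diophantine graph. A c.e.\ subset of $\Aut(K)^m$ has a c.e.\ image in $K^{km}$. That image is Diophantine, and hence so is the subset itself.
\end{proof}

\section{Interpretability of arithmetic}

\subsection{Rank at least three}

\begin{theorem}\label{th:Tarski}
For every $n\geq3$ the ring $\Z$ is interpretable, with parameters, in $\Aut(F_n)$ and in $\Out(F_n)$. The elementary theories of these groups, in the pure language of groups, are undecidable and unstable.
\end{theorem}

\begin{proof}
For $n\geq4$, take $\varphi\in\Aut(F_{n-2})$ of infinite order. By Theorem~\ref{th:main}, the subgroup $\langle\varphi\rangle$ and the relation $\{(\varphi^i,\varphi^j,\varphi^{ij})\mid i,j\in\Z\}$ are Diophantine.

Let $n=3$, and identify $E=\langle a,b\rangle$ with $\rho(E)$. It is definable by Lemma~\ref{le:centralizer}. So is the centralizer $\langle a\rangle\cong\Z$ of $a$ in $E$. Let $\tau_m\in\Aut(E)$ fix $a$ and send $b$ to $ba^m$. We claim that
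\begin{equation}\label{eq:div}
m\mid l\quad\Longleftrightarrow\quad\exists w\in E\ \big(ba^l=w^{-1}\,b\,\tau_m(w)\big).
\end{equation}
If $w$ exists, abelianization shows that $l$ is $m$ times the exponent sum of $b$ in $w$. Conversely, $y\sim w^{-1}y\,\tau_m(w)$ is an equivalence relation on $E$, and taking $w=y$ gives $y\sim\tau_m(y)$. Hence $b\sim ba^{mj}$ for all $j\in\Z$.

There is $g\in\A$ with $gag^{-1}=a$ and $gbg^{-1}=ba^m$, namely the extension of $\tau_m$ that fixes $d$. Every such $g$ induces $\tau_m$ on $E$. So \eqref{eq:div} defines divisibility on $\langle a\rangle$.

Multiplication is definable in $(\Z;+,\mid,1)$ by a classical argument (compare \cite{Robinson,TMR}). The equality $y=x^2$ holds exactly when $y+x$ generates $x\Z\cap(x+1)\Z$ and $y-x$ generates $x\Z\cap(x-1)\Z$. Products are then recovered from $2xy=(x+y)^2-x^2-y^2$.

Finally, a structure that interprets $\Z$ with parameters has an undecidable theory \cite{TMR}. It also interprets an infinite linear order, so it is unstable.
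\end{proof}

\subsection{Torelli groups of surfaces}

The counterpart of $\IA$ for a closed orientable surface $S$ is the Torelli group $\I$, the kernel of the action of $\Mod(S)$ on $H_1(S;\Z)$. Here centralizers define an abelian quotient of a free group, and the argument of \cite{BS,CG} applies.

We use the basic properties of Dehn twists and canonical reduction systems \cite{FM}, and two facts from \cite{Ivanov}.
\begin{itemize}
\item[1)] An element of $\I$ that preserves a multicurve preserves each of its curves and each complementary component. The mapping class it induces on a component is trivial or has infinite order.
\item[2)] An infinite normal subgroup of the pure mapping class group of a surface with four punctures contains two independent pseudo-Anosov classes. The common centralizer of such a pair is finite.
\end{itemize}

\begin{theorem}\label{th:Torelli}
If $S$ has genus at least three, then the Diophantine problem in $\I$ is undecidable.
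\end{theorem}

\begin{proof}
Let $Y\subset S$ be a four-holed sphere with connected complement $Y'$. Its boundary classes $\delta_1,\ldots,\delta_4$ sum to zero and span an isotropic subgroup of rank three. The group $\Mod(Y)$ embeds in $\Mod(S)$ and equals $\Z^4\times F$. Here $\Z^4$ is generated by the boundary twists, and $F$ is free on twists $a=T_\alpha$, $b=T_\beta$ about curves of classes $\delta_1+\delta_2$ and $\delta_2+\delta_3$.

A product of these six twists acts on homology as the identity plus the corresponding sum of tensors $[\gamma]\otimes[\gamma]$, viewed as endomorphisms through the intersection form. The six tensors are linearly independent. Hence
$$N:=\I\cap\Mod(Y)=[F,F].$$
The reducible elements of $F$ are conjugate to powers of $a$, $b$ or $ab$. So every non-trivial element of $N$ is pseudo-Anosov on $Y$.

Choose curves $\alpha',\beta'\subset Y'$ that separate the four boundary curves in the same ways as $\alpha,\beta$. They are homologous to $\alpha,\beta$, and they intersect essentially. Thus $[T_{\alpha'},T_{\beta'}]$ lies in $\I$ and has infinite order on the interior of $Y'$. By 2), $\I$ contains two elements supported on $Y'$ that are independent pseudo-Anosov classes there. An element of $\I$ commuting with both preserves $\partial Y$. By 1) and 2) it is trivial on the interior of $Y'$, so it lies in $\Mod(Y)$. Hence their common centralizer is $N$, and $N$ is Diophantine.

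Fix non-commuting $u,v\in N$. The stabilizer of $Y$ in $\I$ is the Diophantine subgroup $P=\{g\in\I\mid gug^{-1}\in N\}$. Restriction to the interior of $Y$ gives a homomorphism $\pi\colon P\to F$. It is onto, since $T_\alpha T_{\alpha'}^{-1}$ and $T_\beta T_{\beta'}^{-1}$ lie in $P$. Its kernel is the centralizer of $u,v$ in $P$, and $\pi^{-1}([F,F])=N\ker\pi$. Both are Diophantine. Therefore any finite system of equations and congruences modulo $[F,F]$ over $F$ translates effectively into a system of equations over $\I$.

Such systems define multiplication on $\langle a\rangle=C_F(a)$. Indeed, $l=mk$ if and only if there are
$$y\in C_F(a^mb),\qquad y'\in C_F(ab),\qquad z\in C_F(b)$$
with $y\equiv a^lz$ and $y'\equiv a^kz$ modulo $[F,F]$. The result follows from the undecidability of Hilbert's tenth problem \cite{Mat}.
\end{proof}

\section{Applications and open problems}

\subsection{Richness and Malcev's problem}

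\begin{cor}\label{co:rich}
Let $n\geq4$, let $\A$ be $\Aut(F_n)$ or $\Out(F_n)$, and put $H=\Aut(F_{n-2})$. Then:
\begin{itemize}
\item[1)] A subset of $H^m$ is definable in $\A$ if and only if it is arithmetic. In particular, this describes the subgroups of $H$ that are definable in $\A$.
\item[2)] Every finitely generated subgroup of $H$, including $H$ itself, is rich in $\A$.
\item[3)] For each $m$ there is a finite system $\Sigma_m(y_1,\ldots,y_m,y,\bar x)$ such that, for all $h_1,\ldots,h_m,h\in H$, the system $\Sigma_m(\bar h,h,\bar x)$ is solvable in $\A$ if and only if $h\in\langle h_1,\ldots,h_m\rangle$.
\end{itemize}
\end{cor}

\begin{proof}
1) Transport addition and multiplication to $H$ along a computable bijection $\N\to H$. Their graphs are Diophantine by Theorem~\ref{th:main}, so all arithmetic relations on $H$ are definable. The converse holds because $\A$ is finitely generated with decidable word problem.

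2) For a finitely generated $B\leq H$, the structure $HF(B)$ is computable. Its definable relations are therefore arithmetic, and 1) applies.

3) The relation in question is c.e.
\end{proof}

For example, 2) applies to the braid groups on at most $n-2$ strands, and to the mapping class groups of surfaces with one boundary component and genus at most $(n-2)/2$, through their standard actions on free groups.

\subsection{Actions of finitely presented groups on a free group}

Khramtsov \cite{Khramtsov} proved that, for $n\geq3$, an endomorphism of $\Aut(F_n)$ is either an automorphism or has image of order at most two. This lets us remove the coefficients.

\begin{cor}
Fix $n\geq4$. No algorithm decides, given a finite presentation of a group $B$ and a word $h$, whether $B$ has an action on $F_n$ by automorphisms in which $h$ acts non-trivially. In particular, the universal theory of $\Aut(F_n)$ without parameters is undecidable.
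\end{cor}

\begin{proof}
The group $\A=\Aut(F_n)$ is finitely presented. Fix a non-trivial commutator $h\in\A$. Given a finite system $\Sigma(\bar x)$ over $\A$, let $B$ be the quotient of $\A*F(\bar x)$ by the relations $\Sigma$. A solution gives a homomorphism $B\to\A$ that is the identity on $\A$, and so does not kill $h$.

Conversely, a homomorphism $B\to\A$ that does not kill $h$ induces an automorphism of $\A$. Composing it with the inverse of that automorphism, we obtain a solution of $\Sigma$. Now apply Theorem~\ref{th:H10}.
\end{proof}

\subsection{Open problems}

\begin{remark}\rm
In Theorem~\ref{th:main} the subgroup $\Aut(F_{n-2})$ cannot be replaced by the whole group $\A$. Indeed, $\A$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup. By \cite{AF}, every $\forall\exists$-sentence with parameters that holds in $\A$ also holds in $\A*\langle t\rangle$. Suppose that a Diophantine formula $\psi(x)$ defined $\A\setminus\{1\}$. Transferring $\forall x\,(x=1\vee\psi(x))$ gives $\psi(t)$. The retraction $t\mapsto1$ then gives $\psi(1)$ in $\A$, a contradiction.
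\end{remark}

Our arguments leave the following cases open.

\begin{problem}
Is the Diophantine problem decidable in $\Aut(F_2)$, $\Aut(F_3)$ or $\Out(F_3)$?
\end{problem}

\begin{problem}
Let $n\geq4$. Is $\Aut(F_{n-1})$ rich in $\Aut(F_n)$? Is $\Aut(F_n)$ itself rich?
\end{problem}

\begin{problem}
Is the ring $\Z$ interpretable in a braid group, or in the full mapping class group of a closed surface?
\end{problem}

\end{document}
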